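\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Mod}[1]{\ (\textup{mod}\ #1)}
\newcommand{\Zag}{\mathscr{L}}
\newcommand{\MT}{\mathbf{MT}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[The fourth moment of symmetric square $L$-functions]{The Fourth Moment of Maass Form Symmetric Square $L$-Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Balkanova and Frolenkov recently evaluated the cubic moment of the central values of symmetric square $L$-functions of Hecke--Maass cusp forms. We evaluate the fourth moment unconditionally. Over spectral parameters of size $T$, the main term has order $T^2(\log T)^{10}$ and agrees with the random matrix prediction, and the error term is $O(T^2(\log T)^{13/2})$. The proof combines a reciprocity formula for the twisted second moment with a large sieve inequality for primitive vectors of planar lattices.
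\end{abstract}

\maketitle

\section{Introduction}

Let $u_j$ run over the Hecke--Maass cusp forms for $\SL_2(\Z)$, with Laplace eigenvalues $1/4+t_j^2$, Hecke eigenvalues $\lambda_j(n)$ and harmonic weights $\alpha_j$. Mean values of symmetric square $L$-functions have been studied since the work of Luo--Sarnak \cite{LS} on quantum ergodicity and of Iwaniec--Michel \cite{IM} in the level aspect. Put
\[
\M_n(r;h):=\sum_j h(t_j)\alpha_j\lambda_j(r^2)L(\sym^2u_j,1/2)^n .
\]
The family is symplectic. For $h$ concentrated on $t\asymp T$, the conjectures of \cite{KS,CFKRS} predict that $\M_n(1;h)$ is asymptotically $T^2$ times a polynomial in $\log T$ of degree $n(n+1)/2$.

For holomorphic forms on average over the weight, the case $n=2$ is due to Khan \cite{Kh} and the case $n=3$ to Das and Khan \cite{DK}. For Maass forms, Khan and Young \cite{KY} bounded the second moment in windows of length $T^{1/5+\epsilon}$, and Balkanova and Frolenkov \cite{BF} evaluated the cubic moment in windows of length $T^{6/7+\epsilon}$.

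The fourth moment is the boundary case. There are about $T^2$ forms with $t_j\asymp T$, and a single central value as large as the convexity bound $T^{1/2}$ would contribute about as much as the whole family. The best unconditional estimate that we know of in the literature is $\M_4(1;h)\ll T^{3+\epsilon}$, which follows from the second moment and convexity. The large sieve for symmetric squares in \cite{Y1} does not improve on it. We prove the conjectured asymptotic formula.

\begin{thm}\label{thm:4mom}
Let $h(t)=w(|t|/T)$, where $w$ is smooth and compactly supported in $(0,\infty)$. Then
\begin{equation}\label{4mom}
\M_4(1;h)=\frac{2}{\pi^2}\int_0^\infty th(t)P_{10}(\log t)\,dt+O\left(T^2(\log T)^{13/2}\right),
\end{equation}
where $P_{10}$ is the polynomial of degree ten given by \eqref{P10}. In particular,
\begin{equation}\label{4momsharp}
\sum_{t_j\le T}\alpha_jL(\sym^2u_j,1/2)^4\sim
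\frac{T^2(\log T)^{10}}{4725\pi^2}\prod_p\left(1+\frac{4}{p^{3/2}}-\frac4{p^{5/2}}-\frac1{p^4}\right).
\end{equation}
\end{thm}

This confirms the four leading coefficients of the conjecture. The same number is known for the fourth moment of quadratic Dirichlet $L$-functions, by the work of Shen and Stucky \cite{SS}, which builds on that of Li \cite{Li}. As in those papers, the saving is a power of $\log T$. We do not obtain windows of length $T^{1-\delta}$.

The cubic moment requires $\M_2(r;h)$ for $r$ up to $T$, and the fourth moment requires it for $r$ up to $T^2$. In this range the dual sum cannot be treated as an error term, so we compute it. A \emph{discriminant} is an integer congruent to $0$ or $1$ modulo $4$. A non-zero discriminant is uniquely $\Delta g^2$, where $\Delta$ is fundamental or $1$. Define the Sali\'e sums
\[
W(D,v;c):=\sum_{\substack{x\Mod{2c}\\x^2\equiv D\Mod{4c}}}e\left(\frac{vx}{2c}\right).
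\]

\begin{thm}\label{thm:2mom}
Let $h$ be as above. Let $\Cc_2$ and $\MT_2$ be the contribution of the continuous spectrum and the main term, defined in \eqref{C2} and \eqref{MT2}. For all $r\ge1$,
\begin{equation}\label{2mom}
\M_2(r;h)+\Cc_2(r;h)=\MT_2(r;h)+\Sigma_2(r;h)+O\left(T^{1+\epsilon}r^{-1/2+\epsilon}+r^2T^{-A}\right),
\end{equation}
where, with $l$ running over discriminants,
\begin{equation}\label{Sigma2}
\Sigma_2(r;h)=T^2\sum_{kc=r}\frac1c\sum_{l\ne0}\mathfrak a_k(l)W(l,1;c)\,\mathcal H\left(\frac{T^2l}{c^2}\right).
\end{equation}
The coefficients $\mathfrak a_k(l)$ are given by \eqref{ak}. The function $\mathcal H$ is linear in $h$ and independent of $r$. They satisfy
\begin{equation}\label{akH}
\mathfrak a_k(\Delta g^2)\ll k^{-1/2}(gk)^\epsilon L(1/2,\chi_\Delta)^2,\qquad
y^i\mathcal H^{(i)}(y)\ll|y|^{-\epsilon}(1+|y|)^{-A}.
\end{equation}
\end{thm}

Our proof of Theorem \ref{thm:2mom} follows the route of \cite{BF}, which passes through Zagier's $L$-series and their Voronoi formula. The additional step is to evaluate the sum over the moduli exactly. Quadratic characters already appear on the dual side of the second moment in \cite{IM,KY}. Nelson \cite{Ne} relates such moments to forms of half-integral weight through the theta correspondence, and that point of view suggested the shape of \eqref{dual} below.

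To deduce Theorem \ref{thm:4mom}, we must bound sums of $\mathfrak a_1(l)W(l,1;ab)$ over $l\asymp T^2$ and $a,b\asymp T$. We need square-root cancellation in $(a,b)$, and can afford to lose only a few logarithms. The arguments of \cite{Li,SS} reach this precision because $\chi_l$ is essentially unchanged by $l\mapsto lp^2$. Sali\'e sums have no such invariance. Instead, we unfold the sum into an integral over the space of lattices. The modulus $ab$ becomes the determinant of two primitive vectors, and the Sali\'e sum splits into a function of each vector. The resulting bilinear form is controlled by Lemma \ref{lem:sieve}.

That lemma is a version of Young's large sieve for rationals \cite{Y2}, with one logarithm in place of an $\epsilon$-power. We prove it with a positive definite variant of the delta method of \cite{DFI}, built from a function whose Fourier transform is its negative. Jiang, Lau and Tang \cite{JLT} use such a function in a closely related way for the quadratic large sieve.

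Section \ref{sec:not} fixes notation. Sections \ref{sec:first}--\ref{sec:second} derive an exact formula for the shifted second moment, and Section \ref{sec:proof2} deduces Theorem \ref{thm:2mom}. The large sieve is proved in Section \ref{sec:sieve} and applied to Sali\'e sums in Section \ref{sec:bil}. Section \ref{sec:Sigma4} bounds the off-diagonal part of the fourth moment, and Section \ref{sec:proof1} computes the main term.

\section{Notations and preliminaries}\label{sec:not}

We write $e(x)=e^{2\pi ix}$ and $\widehat F(y)=\int F(x)e(-xy)dx$. The Ramanujan sum is $R_q(n)$, and $\tau_{it}(n)=\sum_{ab=n}(a/b)^{it}$. The constant $\epsilon>0$ is arbitrarily small, $A$ is arbitrarily large, and $T$ is large. In $h(t)=w(|t|/T)$ the function $w$ is supported in a fixed compact set, but it may be complex valued and may depend on $T$. Every estimate involving $h$ carries an implicit factor $\|w\|_{C^k}$, with $k$ independent of $T$ and $w$.

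We normalize $u_j=\sqrt y\sum_n\rho_j(n)K_{it_j}(2\pi|n|y)e(nx)$ to have norm one, and put $\alpha_j=|\rho_j(1)|^2/\cosh(\pi t_j)$. Let
\[
L_j(s)=L(\sym^2u_j,s)=\zeta(2s)\sum_{n\ge1}\frac{\lambda_j(n^2)}{n^s},\qquad
E_t(s)=\zeta(s)\zeta(s+2it)\zeta(s-2it).
\]
Thus $E_t$ arises from $L_j$ on replacing $\lambda_j$ by $\tau_{it}$. Put
\[
L_\infty(s,t)=\pi^{-3s/2}\Gamma\left(\frac s2\right)\Gamma\left(\frac s2+it\right)\Gamma\left(\frac s2-it\right),\qquad
\gamma_t(z)=\frac{L_\infty(1/2+z,t)}{L_\infty(1/2,t)}.
\]
The function $\gamma_{t_j}(z)L_j(1/2+z)$ is entire and even. By Stirling's formula, $\partial_t^k\gamma_t(z)\ll T^{\Re z-k}e^{O(|z|)}$ for $t\asymp T$ and $-1/4\le\Re z\le A$.

For $\z=(z_1,\dots,z_n)$ and $\eta\in\{\pm1\}^n$ we write
\[
s_i=\tfrac12+z_i,\qquad \eta\z=(\eta_iz_i)_i,\qquad\gamma_t(\z)=\prod_i\gamma_t(z_i),\qquad Z(\z)=\prod_{i\le j}\zeta(1+z_i+z_j).
\]
If $F$ is symmetric and holomorphic near $0$, then $\sum_\eta F(\eta\z)Z(\eta\z)$ is holomorphic near $0$. Indeed, its poles are at most simple, and it is invariant under the reflection in each polar hyperplane.

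The Hecke relations give
\begin{gather}
\lambda_j(r^2)\sum_{m\ge1}\frac{\lambda_j(m^2)}{m^s}=\sum_{e_1e_2\mid r}\frac{\mu^2(e_1)}{(e_1e_2)^s}\sum_{m\ge1}\frac{\lambda_j((mr/e_2)^2)}{m^s},\label{hecke}\\
L_j(s_1)L_j(s_2)=Z(\z)\sum_{r\ge1}X_r(\z)\lambda_j(r^2),\qquad X_r(\z):=\sum_{dab=r}\frac{\mu^2(d)}{(da)^{s_1}(db)^{s_2}}.\label{Xr}
\end{gather}
For $\z=(z_1,z_2)$ define
\begin{align}
\M_2(r;\z;h)&=\sum_jh(t_j)\alpha_j\lambda_j(r^2)L_j(s_1)L_j(s_2),\notag\\
\Cc_2(r;\z;h)&=\frac1\pi\int_\R\frac{h(t)\tau_{it}(r^2)E_t(s_1)E_t(s_2)}{\zeta(1+2it)\zeta(1-2it)}\,dt,\label{C2}\\
\MT_2(r;\z;h)&=\frac2{\pi^2}\int_0^\infty\frac{th(t)}{\gamma_t(\z)}\sum_\eta\gamma_t(\eta\z)Z(\eta\z)X_r(\eta\z)\,dt.\label{MT2}
\end{align}
The argument $\z$ is omitted when it is zero.

We need an approximate functional equation whose weight is a derivative along the hyperbolas $ab=\text{const}$. Let $\D=x_2\partial_{x_2}-x_1\partial_{x_1}$ and $G(z)=(1-4z^2)e^{z^2}$, and put
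\begin{equation}\label{Vdef}
V(x_1,x_2;t)=\frac4{(2\pi i)^2}\int_{(1)}\int_{(1)}\frac{\gamma_t(\z)Z(\z)G(z_1)G(z_2)}{(Tx_1)^{z_1}(Tx_2)^{z_2}}\,\frac{z_1+z_2}{z_1^3z_2}\,dz_1dz_2.
\end{equation}

\begin{lem}\label{lem:afe}
One has
\begin{equation}\label{afe}
L_j(1/2)^2=\sum_{d,a,b\ge1}\frac{\mu^2(d)\lambda_j((dab)^2)}{d\sqrt{ab}}\,(\D V)\left(\frac{da}T,\frac{db}T;t_j\right).
\end{equation}
For $t\asymp T$, the function $V$ and its images under products of $x_1\partial_{x_1}$, $x_2\partial_{x_2}$ and $T\partial_t$ are $\ll(x_1x_2)^{-\epsilon}(1+x_1+x_2)^{-A}$.
\end{lem}

\begin{proof}
The operator $\D$ multiplies the integrand by $z_1-z_2$, which turns the rational factor into $1/(z_1z_2)-z_2/z_1^3$. The even function $F(z)=\gamma_{t_j}(z)L_j(1/2+z)G(z)$ satisfies $\int_{(1)}F(z)dz/z=\pi iF(0)$ and $\int_{(1)}F(z)z\,dz=0$. So \eqref{afe} follows from \eqref{Xr}. For the bounds, move each contour to real part $\epsilon$ or $A$.
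\end{proof}

For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma=\SL_2(\Z)$ with $c\neq0$, define a matrix with indices modulo $2$ by
\[
\varrho(\gamma)_{mn}=\frac1{\sqrt{2|c|}}\sum_{\substack{x\Mod{2c}\\x\equiv m\Mod2}}e\left(\frac{ax^2-2xn+dn^2}{4c}\right).
\]
The theta series $\sum_{x\equiv m\,(2)}e(x^2\tau/4)$, $m=0,1$, transform under a unitary representation $\rho$ of the metaplectic cover of $\Gamma$. With the principal square root,
\begin{equation}\label{weil}
\rho\bigl(\gamma,\sqrt{c\tau+d}\bigr)=e(-\sgn(c)/8)\varrho(\gamma),\qquad
\rho\left(\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right),1\right)=\operatorname{diag}(1,i);
\end{equation}
see \cite[Proposition 1.6]{Sh}. We have $\varrho(-\gamma)=\varrho(\gamma)$ and $\varrho(\gamma^{-1})=\varrho(\gamma)^*$. If $\gamma,\gamma',\gamma\gamma'$ have lower left entries $c>0$, $c'>0$, $c''\ne0$, then comparing square roots in \eqref{weil} gives
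\begin{equation}\label{cocycle}
\varrho(\gamma\gamma')=e(-\sgn(c'')/8)\varrho(\gamma)\varrho(\gamma').
\end{equation}
For discriminants $m,n$ and $c\ge1$ put
\[
K(m,n;c)=\sqrt{\frac2c}\ \sum_{\substack{a\Mod c\\(a,c)=1}}\varrho(\gamma)_{mn}\,e\left(-\frac{am+dn}{4c}\right).
\]
The relation $\varrho(\gamma^{-1})=\varrho(\gamma)^*$ shows that $K$ is symmetric in $m,n$. Summing over $a$ and then expanding the Ramanujan sum, we find
\begin{equation}\label{KW}
K(D,u^2;c)=\frac1c\sum_{\substack{x\Mod{2c}\\x\equiv D\Mod 2}}e\left(\frac{ux}{2c}\right)R_c\left(\frac{x^2-D}4\right)=\sum_{d\mid(c,u)}\mu(d)W\left(D,\frac ud;\frac cd\right).
\end{equation}
In particular, $K(D,1;c)=W(D,1;c)$ and $|K(1,1;c)|\le\tau(c)$.

Zagier's $L$-series is $\Zag_D(s)=\zeta(2s)\ell_D(s)$, where $\ell_D(s)=\sum_cK(D,0;c)c^{-s}$. By \cite[Proposition 3]{Za},
\begin{equation}\label{zagier}
\Zag_{\Delta g^2}(s)=L(s,\chi_\Delta)\sum_{d\mid g}\mu(d)\chi_\Delta(d)d^{-s}\sigma_{1-2s}(g/d).
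\end{equation}

Finally, \cite[Proposition 1.3]{SS} states that, for a certain fixed bump function $G_0$ and all $X,N\ge1$,
\[
\sum_{X<|\Delta|\le2X}\Bigl|\sum_n\frac{\chi_\Delta(n)}{n^{1/2+it}}G_0\left(\frac nN\right)\Bigr|^4\ll(1+|t|)^2\left(X+N^2\log\left(2+\frac{N^2}X\right)\right)\log^6(2+XN).
\]
Apply this, after Mellin inversion, to the dyadic blocks in the approximate functional equation of $L(1/2,\chi_\Delta)$. There are $O(\log 2X)$ blocks with $N\le\sqrt X$, and the others decay rapidly. Minkowski's inequality gives
\begin{equation}\label{quad4}
\sum_{|\Delta|\le X}L(1/2,\chi_\Delta)^4\ll X(\log2X)^{10}.
\end{equation}
Any exponent below $17$ here would suffice for \eqref{4momsharp}.

\section{The first twisted moment}\label{sec:first}

Let $h^\sharp$ be even, entire and rapidly decreasing in horizontal strips. The Kuznetsov formula reads
\begin{multline}\label{kuz}
\sum_jh^\sharp(t_j)\alpha_j\lambda_j(m)\lambda_j(n)+\frac1\pi\int_\R\frac{h^\sharp(t)\tau_{it}(m)\tau_{it}(n)}{|\zeta(1+2it)|^2}dt\\
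=\frac{k(0)}{\pi^2}\one_{m=n}+\sum_{c\ge1}\frac{S(m,n;c)}c\phi\left(\frac{4\pi\sqrt{mn}}c\right),
\end{multline}
where, by the Mehler--Sonine integral \cite[10.9.8]{HMF},
\[
\phi(x)=\frac2{\pi^2}\int_\R\cos(x\cosh\xi)k(\xi)\,d\xi,\qquad k(\xi)=\int_\R t\tanh(\pi t)h^\sharp(t)e^{2it\xi}dt.
\]

\begin{lem}\label{lem:test}
One can choose $h^\sharp$, linearly in $h$, with the following properties. On $\R$ we have $h^\sharp(t)-h(t)\ll T^{-A}(1+|t|)^{-A}$, and for complex $|t|\le1$ we have $h^\sharp(t)\ll T^{-A}$. For $x>0$,
\[
\phi(4\pi x)=e(2x)\Phi(x)+e(-2x)\Phi(-x),\qquad\Phi(x)=Tf_0(x/T^2),
\]
where $y^if_0^{(i)}(y)\ll\min(|y|^A,|y|^{-1/2})$.
\end{lem}

\begin{proof}
Let $\widehat\omega$ be smooth, even, compactly supported and equal to $1$ near $0$. The entire function
\[
p(t)=1-\cosh(\pi t)e^{-t^2}\sum_{n\ge0}\frac{(-1)^n(2n+1)e^{-(n+1/2)^2}}{\pi(t^2+(n+1/2)^2)}
\]
vanishes on $i(\Z+1/2)$ and is $1+O(e^{-(\Re t)^2/2})$ in horizontal strips. Put $h^\sharp=p^2\cdot(h*\omega)$. The first assertion holds, also for derivatives, because $\widehat h(\xi)\ll T(1+T|\xi|)^{-A}$. The second holds because $\omega$ decreases rapidly in horizontal strips.

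The function $t\tanh(\pi t)h^\sharp(t)$ is entire and vanishes on $\frac i2\Z$. Integration by parts and a contour shift give
\[
k^{(i)}(\xi)\ll T^{2+i}(1+T|\xi|)^{-A}e^{-A|\xi|},
\]
and Fourier inversion gives $\int k(\xi)e^{m\xi}d\xi=0$ for $m\in\Z$. The substitution $v=2T\sinh(\xi/2)$ yields the formula for $\phi$, with
\[
f_0(y)=\int_\R e(yv^2)k_0(v)\,dv,\qquad k_0(v)=\frac{k(\xi)}{\pi^2T^2\cosh(\xi/2)}.
\]
The function $k_0$ is Schwartz uniformly in $T$, and its even moments vanish. Taylor's formula gives the bound for $|y|\le1$. For $|y|\ge1$ we have $|f_0(y)|\le|2y|^{-1/2}\|\widehat{k_0}\|_1$, and applying $y\partial_y$ replaces $k_0$ by $-\frac12(vk_0)'$.
\end{proof}

Let $\Phi_1$ be the Fourier transform of $|x|^{-s_1}\Phi(x)$. The next lemma is a form of the first moment formula of \cite{Bal}, which goes back to \cite{Za}.

\begin{lem}\label{lem:first}
For $\Re s_1>3$ and $M\in\mathbb N$,
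\[
\sum_{n,c\ge1}\frac{S(n^2,M^2;c)}{c\,n^{s_1}}\phi\left(\frac{4\pi nM}c\right)=M^{s_1-1}\sum_{u\in\Z}\ell_{u^2+4uM}(s_1)\Phi_1\left(\frac uM\right).
\]
\end{lem}

\begin{proof}
The left side is the sum of $c^{-1}|n|^{-s_1}S(n^2,M^2;c)e(2nM/c)\Phi(nM/c)$ over $c\geq 1$ and $n\neq0$. Apply Poisson summation in $n$ modulo $c$. With $b=2M+u$, opening the Kloosterman sum and using \eqref{KW} gives
\[
\sum_{y\Mod c}S(y^2,M^2;c)e\left(\frac{by}c\right)=\sum_{y\Mod c}R_c(y^2+by+M^2)=cK(b^2-4M^2,0;c).
\]
The Fourier integral equals $(c/M)^{1-s_1}\Phi_1(u/M)$. Summing over $c$ finishes the proof.
\end{proof}

\section{The Voronoi summation formula}\label{sec:vor}

Let $\mathcal F_zf$ denote the Fourier transform of $|x|^{z-1}f(1/x)$. For $y\ne0$ we define $\mathcal F_zf(y)$ by summing over a smooth dyadic partition of $x$. Put
\[
\Phi_2=\mathcal F_{z_1-z_2}\Phi_1,\qquad\Phi_3=\mathcal F_{-z_1}\left[e\left(\frac{\sgn y}8-\frac y4\right)\Phi_2(y)\right].
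\]
Let $\mathcal S_a$ be the space of smooth functions on $\R\setminus\{0\}$ with $y^if^{(i)}(y)\ll|y|^{-a}(1+|y|)^{-A}$ for all $i$ and $A$.

\begin{lem}\label{lem:Phi3}
One has $\Phi_3(y)=T^{2-2z_1-2z_2}f_3(T^2y)$, where $f_3$ is entire in $\z$. Uniformly in $T$ and locally uniformly in $\z$, the function $f_3$ lies in $\mathcal S_a$ for every $a>3|z_1|+|z_2|$.
\end{lem}

\begin{proof}
Let $f\in\mathcal S_a$. By partial integration, the range $|x|\asymp X$ contributes
\[
\ll X^{a+\Re z}(1+1/X)^{-A}(1+X|y|)^{-A}
\]
to $(y\partial_y)^i\mathcal F_zf(y)$. Hence $\mathcal F_zf$ is entire in $z$ and lies in $\mathcal S_{a'}$ for $a'>\max(0,a+\Re z)$.

The function $|y|^{-1/2}f_0(1/y)$ lies in $\mathcal S_0$. Let $f_1$ be its image under $\mathcal F_{-z_1}$, and let $f_2=\mathcal F_{z_1-z_2}f_1$. Then $\Phi_i(y)=T^{2-2z_i}f_i(T^2y)$ for $i=1,2$. Multiplication by $e(\sgn(y)/8-y/(4T^2))$ preserves $\mathcal S_a$, and one more application of $\mathcal F_{-z_1}$ gives $f_3$.
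\end{proof}

Until the end of Section \ref{sec:second} we assume that
\begin{equation}\label{region}
\Re z_1>3,\qquad\Re(z_2-z_1)>3.
\end{equation}
Then $\Phi_1,\Phi_2,\Phi_3$ are Fourier transforms of smooth functions which vanish to infinite order at $0$ and are $O(x^{-2})$ together with all derivatives. This justifies each use of Poisson summation below.

The next lemma is the formula of \cite{BFV} in the shape we need. The use of $\varrho$ avoids a division into cases modulo $4$.

\begin{lem}\label{lem:vor}
Let $u,c\ge1$, $\beta=u/c$ and $F(x)=|x|^{z_1-z_2-1}\Phi_1(1/x)$. Then
\begin{multline*}
\frac{c^{s_1}}{u^2}\sum_{n\in\Z}\ell_{u^2+4n}(s_1)R_c(n)F\left(\frac n{u^2}\right)\\
=K(0,u^2;c)\Phi_2(0)+\frac{\beta^{-2z_1}}{\sqrt2}\sum_D\ell_D(s_1)K(D,u^2;c)\Phi_3\left(\frac{\beta^2D}4\right).
\end{multline*}
\end{lem}

\begin{proof}
For $\xi\in\mathbb Q$, choose $\gamma_\xi\in\Gamma$ with $\gamma_\xi\infty=\xi$ and lower left entry $c_\xi>0$. The definition of $\ell_D$ and Poisson summation give, for $m\in\{0,1\}$,
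\begin{equation}\label{V0}
\sum_{D\equiv m\Mod4}\ell_D(s_1)F_1(D/4)=\sqrt2\sum_{\xi\in\mathbb Q}c_\xi^{-1-z_1}\varrho(\gamma_\xi)_{m0}\widehat{F_1}(\xi).
\end{equation}
Fix $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma$. Take $m\equiv u\Mod2$ and $F_1(x+u^2/4)=e(ax/c)F(x/u^2)$, so that
\[
\widehat{F_1}(\xi)=u^2e(-u^2\xi/4)\Phi_2(u^2(\xi-a/c)).
\]
After summation over $a$, the point $\xi=a/c$ gives the first term of the lemma.

The other points are $\xi=\gamma\xi'$ with $\xi'\in\mathbb Q$ and $x=\xi'+d/c\ne0$. The lower left entry of $\gamma\gamma_{\xi'}$ is $cc_{\xi'}x$, and $\xi-a/c=-1/(c^2x)$. By \eqref{cocycle}, these points contribute
\[
u^2e\left(-\frac{au^2}{4c}\right)\sum_{n=0,1}\varrho(\gamma)_{un}\sqrt2\sum_{\xi'\in\mathbb Q}c_{\xi'}^{-1-z_1}\varrho(\gamma_{\xi'})_{n0}\,g\left(\xi'+\frac dc\right),
\]
where $g(0)=0$ and
\[
g(x)=|cx|^{-1-z_1}e\left(-\frac{\sgn x}8+\frac{\beta^2}{4x}\right)\Phi_2\left(-\frac{\beta^2}x\right).
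\]
Now read \eqref{V0} from right to left, using
\[
\int_\R g(\xi'+d/c)e(\xi'D/4)\,d\xi'=e\left(-\frac{dD}{4c}\right)c^{-1-z_1}\beta^{-2z_1}\Phi_3(\beta^2D/4).
\]
The sum over $a$ then produces $\sqrt{c/2}\,K(u^2,D;c)$.
\end{proof}

\section{The second twisted moment}\label{sec:second}

We expand $\lambda_j(r^2)L_j(s_2)$ by \eqref{hecke}, and apply \eqref{kuz} and Lemma \ref{lem:first}. With $N=r/e_2$,
\begin{multline}\label{start}
\frac{(\M_2+\Cc_2)(r;\z;h^\sharp)}{\zeta(2s_1)\zeta(2s_2)}=\sum_{e_1e_2\mid r}\sum_{m\ge1}\frac{\mu^2(e_1)}{(e_1e_2m)^{s_2}}\\
\times\left(\frac{k(0)}{\pi^2(Nm)^{s_1}}+(Nm)^{s_1-1}\sum_{u\in\Z}\ell_{u^2+4uNm}(s_1)\Phi_1\left(\frac u{Nm}\right)\right).
\end{multline}
The diagonal contributes $\pi^{-2}k(0)\zeta(s_1+s_2)X_r(\z)$. The term $u=0$ contributes $X_r(-z_1,z_2)$ times a factor independent of $r$.

For $u<0$ we replace $(u,m)$ by $(-u,-m)$, and we put $n=uNm$. The sum over $m$ and $u\ne0$ becomes
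\[
N^{s_2}\sum_{u\ge1}u^{z_1-z_2-1}\sum_{n\equiv0\Mod{uN}}\ell_{u^2+4n}(s_1)F(n/u^2).
\]
We detect the congruence by $(uN)^{-1}\sum_{c\mid uN}R_c(n)$, apply Lemma \ref{lem:vor}, and group the terms by $\beta=u/c$. The terms $u\ne0$ in \eqref{start} then add up to
\begin{equation}\label{beta}
\sum_{\beta\in r^{-1}\mathbb N}\left(\beta^{z_1-z_2}\Phi_2(0)J_r(0,\beta)+\frac{\beta^{-z_1-z_2}}{\sqrt2}\sum_D\ell_D(s_1)J_r(D,\beta)\Phi_3\left(\frac{\beta^2D}4\right)\right),
\end{equation}
where, with $s=s_2$,
\[
J_r(D,\beta)=\sum_{\substack{e_1e_2\mid r\\\beta r/e_2\in\Z}}\frac{\mu^2(e_1)}{(e_1e_2)^s}\left(\frac r{e_2}\right)^{s-1}\sum_{\substack{c\ge1\\\beta c\in\Z}}\frac{K(D,\beta^2c^2;c)}{c^s}.
\]

To evaluate $J_r$ we use an identity for quadratic congruences; compare \cite[Theorem 4.3]{EZ}. For an integral polynomial $Q=[n,b,m]=ny^2+by+m$ with $n\ge1$, let
\[
B(Q)=\sum_{c\ge1}\#\{y\Mod c:c\mid Q(y)\}\,c^{-s}.
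\]
Note that $B[1,b,m]=\zeta(s)\ell_{b^2-4m}(s)$.

\begin{lem}\label{lem:local}
For $\Re s>2$,
\[
\sum_{\substack{e_1e_2^2\mid n\\e_2\mid b}}\frac{\mu^2(e_1)}{e_1^se_2^{2s-1}}B\left[\frac n{e_2^2},\frac b{e_2},m\right]=\sum_{d\mid(n,b,m)}d^{1-s}B\left[1,\frac bd,\frac{nm}{d^2}\right].
\]
\end{lem}

\begin{proof}
Both sides are Euler products. Fix $p$ and put $X=p^{-s}$. In this proof $B(Q)$, $B_1(Q)$ and $C(Q)$ denote the $p$-factors of $B(Q)$, of $B[1,b,nm]$ and of the right side. They are zero for non-integral $Q$. Put $Q'=[n/p^2,b/p,m]$.

If $p\nmid n$, then $C(Q)=B_1(Q)=B(Q)$. It therefore suffices to show that
\begin{equation}\label{rec}
C(Q)=(1+X)B(Q)+pX^2C(Q')\qquad(p\mid n).
\end{equation}
If $p\nmid b$, Hensel's lemma gives $B(Q)=1/(1-X)$ and $C(Q)=(1+X)/(1-X)$. If $p\mid b$ and $p\nmid m$, then $B(Q)=1$, $C(Q')=B_1(Q')$ and $C(Q)=B_1(Q)=1+X+pX^2B_1(Q')$. In both cases \eqref{rec} holds.

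If $p\mid Q$, then
\begin{gather*}
C(Q)=B_1(Q)+pXC(Q/p),\qquad B(Q)=1+pXB(Q/p),\\
B_1(Q)=1+X+pX^2B_1(Q/p).
\end{gather*}
So \eqref{rec} is equivalent to $XB_1(Q/p)+C(Q/p)=(1+X)B(Q/p)+XC(Q')$. This is clear if $p^2\nmid n$. If $p^2\mid n$, then $C(Q')=B_1(Q/p)+pXC(Q'/p)$, and the claim becomes \eqref{rec} for $Q/p$. Induction completes the proof.
\end{proof}

From now on $W(D,v;c)$ is zero unless $D$ is a discriminant and $v,c$ are integers.

\begin{lem}\label{lem:J}
For $\beta\in r^{-1}\mathbb N$,
\[
J_r(D,\beta)=\sum_{\substack{r_0r_1r_2=r\\(r_1,r_2)=1}}\frac{r_2^{s-1}}{r_0r_1^s}\,W\left(\frac D{r_1^2},\beta r_0r_1;r_0\right)\ell_{Dr_2^2/r_1^2}(s).
\]
\end{lem}

\begin{proof}
Let $\mathbb E_x$ be the mean over the integers $x\equiv D\Mod2$, and put $m_x=(x^2-D)/4$. By \eqref{KW}, the mean $\mathbb E_xe(\beta x/2)R_c(m_x)$ equals $K(D,\beta^2c^2;c)$ if $\beta c\in\Z$. Otherwise it vanishes, since $R_c(m_x)$ has period $2c$. Also $m_{x+2Ny}=N^2y^2+Nxy+m_x$. Averaging over $y$, we get
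\[
\one_{\beta N\in\Z}\sum_{\beta c\in\Z}\frac{K(D,\beta^2c^2;c)}{c^s}=\frac1{\zeta(s)}\mathbb E_x\,e(\beta x/2)B[N^2,Nx,m_x].
\]
Lemma \ref{lem:local}, applied to $[r^2,rx,m_x]$, now gives
\[
J_r(D,\beta)=r^{s-1}\mathbb E_x\,e(\beta x/2)\sum_{d\mid(r^2,rx,m_x)}d^{1-s}\ell_{Dr^2/d^2}(s).
\]
Write $d/r=r_1/r_2$ in lowest terms. Then $r=r_0r_1r_2$ and $d=r_0r_1^2$. The conditions on $x$ say that $x=r_1x_0$ with $x_0^2\equiv D/r_1^2\Mod{4r_0}$. These $x$ contribute $(r_0r_1)^{-1}W(D/r_1^2,\beta r_0r_1;r_0)$ to the mean of $e(\beta x/2)$.
\end{proof}

If $r_0=ab^2$ with $a$ square-free, then $W(0,v;r_0)=b\one_{b\mid v}$. Hence, for $\Re z>1$,
\begin{align*}
\sum_\beta\beta^{-z}J_r(0,\beta)&=\zeta(z)\ell_0(s_2)\sum_{\substack{ab^2r_1r_2=r\\(r_1,r_2)=1}}\mu^2(a)(abr_1)^{z-s_2}(abr_2)^{s_2-1}\\
&=\zeta(z)\ell_0(s_2)X_r(z_2-z,-z_2).
\end{align*}
So the first term in \eqref{beta} is a multiple of $X_r(z_1,-z_2)$, and the term $D=0$ is a multiple of $X_r(-z_1,-z_2)$. We have proved that, in the region \eqref{region},
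\begin{equation}\label{exact}
(\M_2+\Cc_2)(r;\z;h^\sharp)-\Sigma_2(r;\z;h)=\sum_{\eta\in\{\pm1\}^2}C_\eta(\z;h)X_r(\eta\z).
\end{equation}
Here the $C_\eta$ do not depend on $r$, we have $C_{(1,1)}(\z;h)=\pi^{-2}k(0)Z(\z)$, and
\begin{multline}\label{dual}
\Sigma_2(r;\z;h)=\frac1{\sqrt2}\sum_{\substack{r_0r_1r_2=r\\(r_1,r_2)=1}}\frac{r_1^{s_1-1}r_2^{s_2-1}}{r_0}\sum_{v\ge1}\left(\frac{r_0}v\right)^{z_1+z_2}\\
\times\sum_{D\ne0}\Zag_{Dr_1^2}(s_1)\Zag_{Dr_2^2}(s_2)W(D,v;r_0)\Phi_3\left(\frac{Dv^2}{4r_0^2}\right).
\end{multline}

The frequency $v$ can be removed by the action of Hecke correspondences on binary quadratic forms, as in \cite{Za2}.

\begin{lem}\label{lem:v}
For $D\ne0$ there are numbers $a_d(D,v)$, independent of $c$, such that $|a_d(D,v)|\le\tau(v)\sqrt d$ and
\[
W(D,v;c)=\sum_{d\mid v^2}a_d(D,v)W(Dv^2/d^2,1;c/d).
\]
\end{lem}

\begin{proof}
For a prime $p$ we claim that
\[
W(D,vp;c)+pW\left(D,\frac vp;\frac c{p^2}\right)=W(Dp^2,v;c)+\left(\frac Dp\right)W\left(D,v;\frac cp\right)+pW\left(\frac D{p^2},v;\frac c{p^2}\right).
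\]
Consider pairs consisting of an integral binary form $Q=[c,x,m]$ of discriminant $Dp^2$ with $0\le x<2c$, and a lattice which contains $\Z^2$ with index $p$ and on which $Q$ is integral. We sum $e(vx/2c)$ over these pairs in two ways.

A given $Q$ has $1+(\frac Dp)\one_{p\mid Q}+p\one_{p^2\mid Q}$ such lattices, which gives the right side. On the other hand, the lattice $p^{-1}\Z\oplus\Z$ gives the second term on the left. The other $p$ lattices correspond to $x=px_0+2cj$ with $0\le j<p$ and $x_0^2\equiv D\Mod{4c}$. Here $x_0$ runs once through the roots modulo $2c$, which gives the first term.

Now fix $\Delta$ and a rational $\xi>0$, and put $t_v(g)=(gv)^{-1/2}W(\Delta g^2,v;gv\xi)$. The claim reads $t_{vp}+t_{v/p}=H_pt_v$, where
\[
(H_pt)(g)=t(gp)+t(g/p)+p^{-1/2}\chi_\Delta(p)\one_{p\nmid g}\,t(g).
\]
The matrix $H_p$ is symmetric with absolute row sums at most $2$, so it has norm at most $2$ on $\ell^2(\mathbb N)$. We obtain $t_v=\prod_{p^n\|v}U_n(H_p/2)\,t_1$, where $U_n$ is the Chebyshev polynomial of the second kind. This operator is independent of $\xi$ and has norm at most $\tau(v)$. Its entry at $(g,g')$ vanishes unless $g'=gv/d$ with $d\mid v^2$. The lemma follows.
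\end{proof}

\section{Proof of Theorem \ref{thm:2mom}}\label{sec:proof2}

The left side of \eqref{exact} continues meromorphically to $\Re z_1,\Re z_2>-1/4$. For $\Sigma_2$ this follows from \eqref{zagier} and Lemma \ref{lem:Phi3}. When $\Re s_i$ passes $1$, the integral $\Cc_2$ acquires constant multiples of the residues of its integrand at $2it=\pm(1-s_i)$.

The coefficients $C_\eta$ can be recovered from the values $r\mid30$. Denote the left side of \eqref{exact} by $\Lambda(r)$. Given $\eta$, label the other three sign vectors $\eta^{(2)},\eta^{(3)},\eta^{(5)}$. Since $X_r$ is multiplicative,
\begin{equation}\label{extract}
C_\eta(\z;h)\prod_{p\mid30}\left(X_p(\eta\z)-X_p(\eta^{(p)}\z)\right)=\sum_{rd=30}\Lambda(r)\mu(d)\prod_{p\mid d}X_p(\eta^{(p)}\z).
\end{equation}
Let $\mathcal K$ be the set of points $(\pm z,\pm2z)$ with $|z|=\epsilon$. The four functions $z\mapsto X_p(\pm z,\pm2z)$ have distinct derivatives at $0$. So for small $\epsilon$ the product on the left of \eqref{extract} does not vanish on $\mathcal K$. Thus the $C_\eta$ continue meromorphically, and \eqref{exact} holds on $\mathcal K$ for every $r$.

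Let $\z\in\mathcal K$. By Lemma \ref{lem:test}, the residues above are $O(r^2T^{-A})$, and $h^\sharp$ may be replaced by $h$ at the same cost. For $r\mid30$, Lemma \ref{lem:Phi3} gives $\Sigma_2\ll T^{-A}$, and the fourth moment of $\zeta$ gives $\Cc_2\ll T^{1+O(\epsilon)}$. Hence
\[
\M_2(r;\z;h)=\sum_\eta C_\eta(\z;h)X_r(\eta\z)+O(T^{1+O(\epsilon)})\qquad(r\mid30).
\]
By the functional equation, $\M_2(r;\z;h)=\M_2(r;\eta\z;h_\eta)$, where $h_\eta(t)=h(t)\gamma_t(\eta\z)/\gamma_t(\z)$. This is again an admissible test function, with norms $T^{O(\epsilon)}$. Comparing the coefficients of $X_r(\eta\z)$ by means of \eqref{extract}, we get
\[
C_\eta(\z;h)=C_{(1,1)}(\eta\z;h_\eta)+O(T^{1+O(\epsilon)})=\frac{2Z(\eta\z)}{\pi^2}\int_0^\infty th_\eta(t)dt+O(T^{1+O(\epsilon)}).
\]
Inserting this into \eqref{exact} shows that, for every $r$ and all $\z\in\mathcal K$,
\[
(\M_2+\Cc_2-\MT_2-\Sigma_2)(r;\z;h)\ll Tr^{-1/2}(rT)^{O(\epsilon)}+r^2T^{-A}.
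\]
On the line $\z=(z,2z)$ the left side is holomorphic for $|z|\le\epsilon$. The maximum principle gives \eqref{2mom}.

Finally, we insert Lemma \ref{lem:v} into \eqref{dual} at $\z=0$, and write $r_0=cd$ and $l=Dv^2/d^2$. This gives \eqref{Sigma2}, with $\mathcal H(y)=f_3(y/4)/\sqrt2$ and
\begin{equation}\label{ak}
\mathfrak a_k(l)=\sum_{\substack{dr_1r_2=k\\(r_1,r_2)=1}}\ \sum_{\substack{Dv^2=ld^2\\d\mid v^2}}\frac{a_d(D,v)}{d\sqrt{r_1r_2}}\Zag_{Dr_1^2}(1/2)\Zag_{Dr_2^2}(1/2).
\end{equation}
By \eqref{zagier} we have $\Zag_{\Delta g^2}(1/2)\ll g^\epsilon|L(1/2,\chi_\Delta)|$. Together with Lemma \ref{lem:Phi3}, this proves \eqref{akH}.\qed

\section{A large sieve inequality for primitive vectors}\label{sec:sieve}

For $y,y'\in\R^2$ put $[y,y']=y_1y_2'-y_2y_1'$, and let $\mathcal R=[1,2]\times[-10,10]$. Define $\kappa_q(n)$, multiplicatively in $q$, by
\[
\kappa_p(n)=R_p(n)+\frac1{p+1},\qquad\kappa_{p^j}(n)=R_{p^j}(n)\quad(j\ge2).
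\]
With $\psi(q)=q\prod_{p\mid q}(1+1/p)$, one checks on prime powers that
\begin{equation}\label{kappa}
\psi(q)\one_{q\mid n}=\sum_{d\mid q}\frac{\psi(d)}d\kappa_d(n),\qquad
R_q(n)=\sum_{\substack{q'd=q\\(q',d)=1}}\frac{\mu(d)}{\psi(d)}\kappa_{q'}(n).
\end{equation}

Let $y,y'$ be primitive vectors in a lattice of covolume one. Then $q\mid[y,y']$ if and only if $y$ and $y'$ define the same point of $\mathbb P^1(\Z/q\Z)$. So $\psi(p^j)\one_{p^j\mid[y,y']}$ is the kernel of the orthogonal projection of $L^2(\mathbb P^1(\Z_p))$ onto the functions on $\mathbb P^1(\Z/p^j\Z)$. Differences of nested projections are positive semidefinite, and so are pointwise products of positive semidefinite kernels. Hence the kernels $\kappa_q([y,y'])$ are positive semidefinite. By \eqref{kappa}, so are the kernels $q\one_{q\mid[y,y']}-\kappa_q([y,y'])$.

\begin{lem}\label{lem:sieve}
Let $Q\ge1$ and $Y>0$. Let $\mathcal V$ be the set of primitive vectors of a lattice of covolume one that lie in $\sqrt Y\mathcal R$. For all complex numbers $a_y$,
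\[
\sum_{q\le Q}\sum_{y,y'\in\mathcal V}\overline{a_y}a_{y'}\kappa_q([y,y'])\ll(Q^2+Y)\log(2+Q+Y)\sum_y|a_y|^2,
\]
with an absolute implied constant.
\end{lem}

\begin{proof}
By positivity we may assume that $Q^2\ge Y$. Put $P=100Q^2$. The slopes $\xi_y=y_2/y_1$ lie in $[-10,10]$ and are $1/(4Y)$-spaced. Thus $|\mathcal V|<P$, and $0<|[y,y']|<P$ for $y\ne y'$.

For $p>P$ it follows that $R_p([y,y'])=p\one_{y=y'}-1$, which is positive semidefinite on $\mathcal V$. Define $\kappa'_q$ like $\kappa_q$, except that $\kappa_p'=R_p$ for $p>P$. Every $\kappa_q'$ is positive semidefinite on $\mathcal V$, and $\kappa'_q=\kappa_q$ for $q\le Q$. Let $\nu$ be completely multiplicative with $\nu(p)=\one_{p\le P}/(p+1)$. Then
\begin{equation}\label{Rk}
R_q=\sum_{q'd=q,\ (q',d)=1}\mu(d)\nu(d)\kappa'_{q'}.
\end{equation}

\emph{Step 1: a partition of unity.} Let $f(x)=(2\pi x^2-1)e^{-\pi x^2}$ and $\Psi_0(x)=\sum_{m\ge1}f(mx)$. By Poisson summation,
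\[
\Psi_0(x)=\frac12-\frac{2\pi}{x^3}\sum_{m\ge1}m^2e^{-\pi m^2/x^2}.
\]
This shows that $\Psi_0(x)>0$ for $0<x\le2/5$. For $x\ge2/5$ every term $f(mx)$ is positive.

The function $f(|\mathbf x|)$ on $\R^2$ is the negative of its Fourier transform. The dual of a planar lattice of covolume one is a rotation of it. For any such lattice and any $t>0$, Poisson summation therefore gives
\[
\sum_{\mathbf x\text{ primitive}}\left(t\Psi_0(t|\mathbf x|)+t^{-1}\Psi_0(|\mathbf x|/t)\right)=t+t^{-1}.
\]
Put $t=\sigma d/d'$, integrate against $(\sigma+1/\sigma)^{-4}d\sigma/\sigma$, and sum over $d,d'\geq1$ with weight $\nu(d)\nu(d')/(dd')$. The resulting measure in $t$ is invariant under $t\mapsto1/t$. With
\[
\Psi_1(x)=\int_0^\infty\frac{\Psi_0(\sigma)\,d\sigma}{x(\sigma/x+x/\sigma)^4},\qquad
\Psi(x)=\sum_{d,d'}\frac{\nu(d)\nu(d')}{d'^2}\Psi_1\left(\frac{dx}{d'}\right),
\]
we conclude that $\sum_{\mathbf x\text{ primitive}}\Psi(|\mathbf x|)$ does not depend on the lattice, and that it is $\ll\sum_d\nu(d)\ll\log P$.

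\emph{Step 2: a positive delta symbol.} Apply Step 1 to the lattice of vectors $(q/Q,Q(q\alpha-a))$ with $q,a\in\Z$. Multiply by $e(n\alpha)$ and integrate over $\alpha\in[0,1]$. With $\omega(\theta)=(Q^{-2}+Q^2\theta^2)^{1/2}$ we obtain
\[
\sum_{q\ge1}R_q(n)\int_\R\Psi(q\omega(\theta))e(n\theta)d\theta=C_0\one_{n=0},\qquad0\le C_0\ll\log P.
\]
Inserting \eqref{Rk} gives
\begin{equation}\label{delta}
\sum_{q\ge1}\kappa'_q(n)\int_\R\Psi^{(q)}(q\omega(\theta))e(n\theta)d\theta=C_0\one_{n=0},
\end{equation}
where
\[
\Psi^{(q)}(x)=\sum_{(d,q)=1}\mu(d)\nu(d)\Psi(dx)=\sum_{d\mid q^\infty}\sum_{d'}\frac{\nu(d)\nu(d')}{d'^2}\Psi_1\left(\frac{dx}{d'}\right)\ge\Psi_1(x).
\]
All these series converge absolutely, by comparison with the case $n=0$ of the first identity.

\emph{Step 3: separation of variables.} Let $\delta>0$ be a small absolute constant. After splitting $\mathcal V$ into $O(1)$ parts, we may assume that $y_1=\sqrt{Y_0}\,e^{u_y}$ with $|u_y|\le\delta$ and $Y\le Y_0\le4Y$. Then $[y,y']=Y_0e^{u_y+u_{y'}}(\xi_{y'}-\xi_y)$. Put $g_q(\theta,s)=e^{-s}\Psi^{(q)}(q\omega(e^{-s}\theta))$. Rescaling $\theta$ in \eqref{delta} gives
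\begin{equation}\label{delta2}
\sum_q\int_\R\sum_{y,y'}\overline{a_y}a_{y'}\kappa_q'([y,y'])e(Y_0\theta(\xi_{y'}-\xi_y))\,g_q(\theta,u_y+u_{y'})\,d\theta=C_0\|a\|^2.
\end{equation}
Let $\mathcal N(a)$ be the left side with $g_q(\theta,0)$ in place of $g_q(\theta,u_y+u_{y'})$. It is a positive semidefinite form on a finite-dimensional space. Let $\|\mathcal N\|$ be its norm.

The integral for $\Psi_1$ is holomorphic in $\Re x>0$, and it shows that $|\Psi_1(xz)|\ll\Psi_1(x)$ for $x>0$ and $|z-1|\le1/4$. Moreover, $\omega(e^{-s}\theta)=\omega(\theta)(1+O(|s|))$. So $g_q(\theta,s)$ is holomorphic and $O(g_q(\theta,0))$ in a fixed disc around $s=0$. Its $n$-th Taylor coefficient is therefore at most $C_1^ng_q(\theta,0)$ in absolute value, with $C_1$ absolute.

Insert the Taylor series into \eqref{delta2} and expand $(u_y+u_{y'})^n$. By the Cauchy--Schwarz inequality for the kernels $\kappa'_q$, the terms of degree $n$ contribute at most
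\[
C_1^n\sum_{i=0}^n\binom ni\mathcal N(au^i)^{1/2}\mathcal N(au^{n-i})^{1/2}\le(2C_1\delta)^n\|\mathcal N\|\,\|a\|^2.
\]
With $\delta=1/(6C_1)$ we get $\|\mathcal N\|\le C_0+\frac12\|\mathcal N\|$. Hence $\|\mathcal N\|\ll\log P$.

Finally, let $\theta_0=1/(1000Q^2)$. For $q\le Q$ and $|\theta|\le\theta_0$ we have $g_q(\theta,0)\gg1$. The mean $m_y$ of $e(Y_0\theta\xi_y)$ over $|\theta|\le\theta_0$ is at least $1/2$, and the sequence $a_y$ is the mean of the sequences $a_ym_y^{-1}e(Y_0\theta\xi_y)$. By convexity, the sum in the lemma is $\ll\theta_0^{-1}\mathcal N(a/m)\ll Q^2\log P\,\|a\|^2$.
\end{proof}

\section{Bilinear forms with Sali\'e sums}\label{sec:bil}

\begin{lem}\label{lem:bil}
Let $f\in\mathbb N$ and $N_1,N_2\ge1/2$. Put $N=\min(N_1,N_2)$ and $C=fN_1N_2$, and let $1\le M\le Y\le C^2$. Let $\Omega$ be smooth and supported in $[1/2,2]^2\times[-1,1]$. For any numbers $\beta_l$ indexed by the discriminants $|l|\le M$,
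\begin{multline*}
\sum_l\beta_l\sum_{a,b\ge1}\frac{W(l,1;fab)}{\sqrt{fab}}(\D\Omega)\left(\frac a{N_1},\frac b{N_2},\frac lM\right)\\
\ll\|\beta\|(\log2C)^{3/2}\left(N+\frac Y{fN}\right)^{1/2}\left(N+\frac{\tau(f)C}{f\sqrt Y}\right)^{1/2}.
\end{multline*}
The implied constant is bounded by a fixed $C^k$-norm of $\Omega$.
\end{lem}

\begin{proof}
By symmetry we may assume that $N=N_2$. In the coordinates $(x_2,x_1x_2)$ the operator $\D$ is $x_2\partial_{x_2}$. We separate the variables of $\Omega$ by Fourier inversion in these coordinates, and absorb the dependence on $l$ into $\beta_l$. It then suffices to bound
\[
S=\sum_l\beta_l\sum_{c\ge1}\lambda(c)\frac{K(l,1;c)}{\sqrt c}w_2\left(\frac cC\right),\qquad
\lambda(c)=\sum_{b\ge1,\ fb\mid c}\frac bNw_1'\left(\frac bN\right),
\]
where $w_1,w_2$ are smooth and supported in $[1/4,4]$ and $[1/5,5]$. We use the formula for $\lambda(c)$ for all $c\in\Z$.

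\emph{Step 1: expansion of $\lambda$.} We have $\one_{b\mid n}=b^{-1}\sum_{q\mid b}R_q(n)$. Since $\int w_1'=0$, Poisson summation gives $\sum_{m\ge1}w_1'(qm/N)\ll q/N$. Thus $\lambda(fn)$ is a combination of the $R_q(n)$, $q\le4N$, with coefficients $O(q/N^2)$. By \eqref{kappa},
\begin{equation}\label{lambda}
\lambda(c)=\one_{f\mid c}\sum_{q\le4N}\lambda_q\kappa_q(c/f),\qquad\lambda_q\ll\sum_{d\le4N/q}\frac{qd}{\psi(d)N^2}\ll\frac1N.
\end{equation}
This is where the derivative $\D$ is needed.

\emph{Step 2: unfolding.} Let $g\in\SL_2(\R)$ have bottom row $y$ with $y_1>0$, and put $x=g\infty$. In these coordinates Haar measure is $dx\,dy$. Lift $g$ to $\tilde g=(g,\sqrt{y_1\tau+y_2})$ with the principal root.

Fix $g_0\in\SL_2(\R)$ and a lift $\tilde g_0$. Every primitive $y\in\Z^2g_0$ is the bottom row of some $g\in\Gamma g_0$. For $y_1>0$ and a discriminant $m$, put
\[
\mathbf u_m(y)=e(mx/4)\,\rho(\tilde g\tilde g_0^{-1})^*\,\mathbf e_m\in\mathbb C^2,
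\]
where $\mathbf e_m$ is the standard basis vector indexed by $m$ modulo $2$. By \eqref{weil}, this does not depend on the choice of $g$.

Given two such vectors, $\gamma=gg'^{-1}\in\Gamma$ has lower left entry $c=[y,y']$. For $c>0$, direct computation gives
\[
\frac ac=x+\frac{y_1'}{cy_1},\qquad\frac dc=-x'+\frac{y_1}{cy_1'}.
\]
The square root in $\tilde g\tilde g'^{-1}$ is a quotient of two numbers with arguments in $(0,\pi/2)$, so it is the principal one. Hence
\[
\mathbf u_m(y)^*\mathbf u_n(y')=e\left(-\frac18\right)\varrho(\gamma)_{mn}\,e\left(-\frac{am+dn}{4c}\right)e\left(\frac{my_1'}{4cy_1}+\frac{ny_1}{4cy_1'}\right).
\]
We integrate over $g_0\in\Gamma\backslash\SL_2(\R)$ and unfold. This leaves a sum over $a$ modulo $c$ and an integral over all $g'$, in which $dx'=dy_1/(cy_1')$. For bounded $F$ with compact support in $y_1,y_1'>0$, we obtain
\begin{multline}\label{unfold}
\int\sum_{[y,y']=c}F(y,y')\mathbf u_m(y)^*\mathbf u_n(y')\,dg_0\\
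=e\left(-\frac18\right)\frac{K(m,n;c)}{\sqrt{2c}}\int_{[y,y']=c}F(y,y')e\left(\frac{my_1'}{4cy_1}+\frac{ny_1}{4cy_1'}\right)\frac{dy_1dy'}{y_1'}.
\end{multline}

Put $Y'=C^2/Y\ge1$. Fix a smooth $\varphi_0\ge0$ which is supported on $\mathcal R$ and positive in its interior. The function $I(t)=\int_{[y,y']=t}\varphi_0(y)\varphi_0(y')dy_1dy'/y_1'$ is smooth and positive on $[1/5,5]$. With $t=[y,y']$ define
\[
F(y,y',v)=\varphi_0(y)\varphi_0(y')\frac{w_2(t)}{I(t)}e\left(-\frac{vy_1'}{4ty_1}-\frac{y_1}{4tY'y_1'}\right).
\]
By \eqref{unfold},
\[
S=\frac{\sqrt2\,e(1/8)}C\int\sum_{y,y'}\lambda([y,y'])\sum_l\beta_lF\left(\frac y{\sqrt Y},\frac{y'}{\sqrt{Y'}},\frac lY\right)\mathbf u_l(y)^*\mathbf u_1(y')\,dg_0.
\]
The derivatives of $F$ are bounded for $|v|\le2$, so Fourier inversion separates its variables. It remains to bound
\[
S'=\frac1C\int\sum_{y,y'}\lambda([y,y'])\,\mathbf a_y^*\mathbf b_{y'}\,dg_0,
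\]
where
\[
\mathbf a_y=\varphi\left(\frac y{\sqrt Y}\right)\sum_l\overline{\beta_l}\,\mathbf u_l(y),\qquad
\mathbf b_y=\varphi'\left(\frac y{\sqrt{Y'}}\right)\mathbf u_1(y),\qquad|\varphi|,|\varphi'|\le\one_{\mathcal R}.
\]

\emph{Step 3: application of the large sieve.} Split the primitive vectors according to their class in $\mathbb P^1(\Z/f\Z)$. Each class consists of primitive vectors of a sublattice of index $f$, which has covolume one after scaling by $f^{-1/2}$. Therefore the forms
\[
\langle\mathbf a,\mathbf b\rangle_q=\sum_{f\mid[y,y']}\kappa_q([y,y']/f)\,\mathbf a_y^*\mathbf b_{y'}
\]
are positive semidefinite. By \eqref{lambda} and the Cauchy--Schwarz inequality,
\[
|S'|^2\ll\frac1{C^2N^2}\Bigl(\sum_{q\le4N}\int\langle\mathbf a,\mathbf a\rangle_q\,dg_0\Bigr)\Bigl(\sum_{q\le4N}\int\langle\mathbf b,\mathbf b\rangle_q\,dg_0\Bigr).
\]
Unfolding and Parseval's identity in $x$ give $\int\sum_y|\mathbf a_y|^2dg_0\ll Y\|\beta\|^2$. We apply Lemma \ref{lem:sieve} to each class and each coordinate, with $Y/f$ in place of $Y$. This shows that the first factor is
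\[
\ll(N^2+Y/f)\,Y\|\beta\|^2\log2C.
\]
In the second factor we majorize the kernel $\kappa_q(n)$ by $q\one_{q\mid n}$. The terms $y=y'$ give $O(qY')$. For the others we use \eqref{unfold}, its complex conjugate, and $|K(1,1;c)|\le\tau(c)$. So the second factor is
\[
\ll Y'\sum_{q\le4N}q\Bigl(1+\sum_{\substack{c\le40Y'\\fq\mid c}}\frac{\tau(c)}{\sqrt c}\Bigr)\ll Y'\Bigl(N^2+\frac{\tau(f)}fN\sqrt{Y'}\log^22C\Bigr).
\]
Since $YY'=C^2$, the lemma follows.
\end{proof}

\section{Evaluation of $\Sigma_4(h)$}\label{sec:Sigma4}

We insert \eqref{afe} for two of the four $L$-values. We then apply Theorem \ref{thm:2mom} with $r=dab$ and the test function $h(t)(\D V)(da/T,db/T;t)$. By Lemma \ref{lem:afe} the error terms add up to $O(T^{1+\epsilon})$. Hence
\begin{equation}\label{split}
\M_4(1;h)=\MT_4(h)-\Cc_4(h)+\Sigma_4(h)+O(T^{1+\epsilon}),
\end{equation}
where the three terms come from $\MT_2$, $\Cc_2$ and $\Sigma_2$.

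\begin{lem}\label{lem:Sigma4}
One has $\Sigma_4(h)\ll T^2(\log T)^{13/2}$.
\end{lem}

\begin{proof}
Let $\Omega_0(x_1,x_2,\cdot)$ be the function $\mathcal H$ attached to $h(t)V(x_1,x_2;t)$. The map $h\mapsto\mathcal H$ is linear and continuous, so it commutes with differentiation in $x_1,x_2$. By \eqref{akH} and Lemma \ref{lem:afe}, the function $\Omega_0$ and its images under products of the operators $x_i\partial_{x_i}$ are
\begin{equation}\label{Omega0}
\ll|x_1x_2x_3|^{-\epsilon}(1+x_1+x_2+|x_3|)^{-A}.
\end{equation}
Moreover,
\[
\Sigma_4(h)=T^2\sum_{d,a,b}\frac{\mu^2(d)}{d\sqrt{ab}}\sum_{kc=dab}\frac1c\sum_{l\ne0}\mathfrak a_k(l)W(l,1;c)(\D\Omega_0)\left(\frac{da}T,\frac{db}T,\frac{T^2l}{c^2}\right).
\]

Put $k_1=(k,d)$, $k=k_1k'$ and $d=k_1d'$. The condition $k\mid dab$ becomes $k'\mid ab$, and
\[
\one_{k'\mid ab}=\sum_{k_2k_3g=k'}\mu(g)\one_{k_2g\mid a}\one_{k_3g\mid b}.
\]
Replace $a,b$ by $k_2ga,k_3gb$, and put $f=d'g$. Then $c=fab$, and the new $a,b$ are unrestricted. Thus
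\[
|\Sigma_4(h)|\le\sum_{k_1,k_2,k_3,f}\ \sum_{g\mid f}\frac{T^2|S|}{k_1\sqrt{k_2k_3f}},
\]
where, with $k=k_1k_2k_3g$,
\[
S=\sum_{l\ne0}\mathfrak a_k(l)\sum_{a,b}\frac{W(l,1;fab)}{(fab)^{3/2}}(\D\Omega_0)\left(\frac{k_1k_2fa}T,\frac{k_1k_3fb}T,\frac{T^2l}{(fab)^2}\right).
\]

Before applying $\D$, we split $\Omega_0$ smoothly into pieces supported on $X_i/2\le|x_i|\le2X_i$, where the $X_i$ are powers of $2$. Put $X=1+X_1+X_2+X_3$ and
\begin{gather*}
N_1=\frac{X_1T}{k_1k_2f},\qquad N_2=\frac{X_2T}{k_1k_3f},\qquad C=fN_1N_2,\\
M=\frac{32X_3C^2}{T^2},\qquad Y=\frac{32(1+X_3)C^2}{T^2}.
\end{gather*}
A piece is empty unless $N_1,N_2\ge1/2$ and $M\ge1$. The pieces with $Y>C^2$ have $X_3\gg T^2$. By \eqref{Omega0} and trivial estimation they contribute $O(1)$ in total.

To the remaining pieces we apply Lemma \ref{lem:bil}. This is permitted because the extra factor $(fab)^{-1}$ and the third argument of $\Omega_0$ depend on $a,b$ only through $ab$, which is annihilated by $\D$. By \eqref{akH} and \eqref{quad4},
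\[
\sum_{0<|l|\le M}|\mathfrak a_k(l)|^2\ll k^{-1+\epsilon}M(\log2M)^{10}.
\]
For $N=\min(N_1,N_2)$ we have
\[
N+\frac Y{fN}\ll X^3N\le\frac{X^3T\sqrt{X_1X_2}}{f\sqrt{k_2k_3}},\qquad
N+\frac{\tau(f)C}{f\sqrt Y}\ll\frac{\tau(f)XT}f .
\]
Since $\sqrt M/C\ll\sqrt{X_3}/T$ and $\log 2C,\log 2M\ll\log(TX)$, the piece contributes to $S$ at most
\[
O\left(\frac{\tau(f)(X_1X_2)^{1/4}X_3^{1/2}}{k^{1/2-\epsilon}f(k_2k_3)^{1/4}}\cdot\frac{(\log T)^{13/2}}{(X_1X_2X_3)^\epsilon X^A}\right).
\]
The sum over the dyadic $X_i$ converges. Therefore
\[
\Sigma_4(h)\ll T^2(\log T)^{13/2}\sum_{k_1,k_2,k_3,f}(k_1k_2k_3f)^{-5/4+\epsilon}\ll T^2(\log T)^{13/2}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:4mom}}\label{sec:proof1}

We now call the integration variables in \eqref{Vdef} $z_3$ and $z_4$.

In $\Cc_4(h)$, the sum over $d,a,b$ reassembles $E_t(s_3)E_t(s_4)$ by \eqref{Xr}. Move both contours to real part $\epsilon$. The poles at $z_i=1/2$ are cancelled by $G$, and those at $z_i=1/2\pm2it$ contribute an exponentially small amount. By Weyl's bound the double integral is $O(T^{2/3+\epsilon})$. Hence
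\begin{equation}\label{C4}
\Cc_4(h)\ll T^{2/3+\epsilon}\int_{t\asymp T}|\zeta(1/2+2it)|^4dt\ll T^{5/3+\epsilon}.
\end{equation}

For the main term, let $\z=(z_1,\dots,z_4)$ and define $\mathcal A$ by
\[
Z(\z)\mathcal A(\z)=Z(z_1,z_2)Z(z_3,z_4)\sum_{r\ge1}X_r(z_1,z_2)X_r(z_3,z_4).
\]
By \eqref{Xr} and the orthonormality of the Hecke polynomials for the Sato--Tate measure, the right side equals
\[
\prod_p\frac2\pi\int_0^\pi\prod_{n=1}^4\prod_{m=-1}^1\left(1-\frac{e^{2im\theta}}{p^{s_n}}\right)^{-1}\sin^2\theta\,d\theta.
\]
So $\mathcal A$ is symmetric. For $\Re z_i\ge-1/10$ its Euler factors are $1+O(p^{-6/5})$, so it is holomorphic and bounded there. With $x=p^{-1/2}$ we have $X_{p^n}(0,0)=(n+1+nx)x^n$, and thus
\begin{equation}\label{A0}
\mathcal A(0)=\prod_p(1-x^2)^4\sum_{n\ge0}(n+1+nx)^2x^{2n}=\prod_p(1+4x^3-4x^5-x^8).
\end{equation}

Put
\[
F_t(z_3,z_4)=\lim_{z_1,z_2\to0}\ \sum_{\eta_1,\eta_2=\pm1}(\gamma_tZ\mathcal A)(\eta_1z_1,\eta_2z_2,z_3,z_4).
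\]
By \eqref{MT2} and \eqref{Vdef},
\[
\MT_4(h)=\frac2{\pi^2}\int_0^\infty th(t)\frac4{(2\pi i)^2}\int_{(\epsilon)}\int_{(\epsilon)}F_t(z_3,z_4)G(z_3)G(z_4)\frac{z_3^2-z_4^2}{z_3^3z_4}\,dz_3dz_4\,dt.
\]
The factor $z_3^2-z_4^2$ cancels the pole on $z_3+z_4=0$. So for real parts at least $-1/10$ the only poles lie on $z_3z_4=0$. We move the two contours in turn to real part $-1/10$. Up to $O(T^{-1/10+\epsilon})$, this leaves the Laurent coefficient of $z_3^2z_4^0$ in
\[
4(z_3^2-z_4^2)F_t(z_3,z_4)G(z_3)G(z_4).
\]
Both exponents are even, so we may replace $4F_t$ by $\sum_{\pm,\pm}F_t(\pm z_3,\pm z_4)$. This sum is holomorphic at the origin, and the required coefficient is its value there, namely $\lim_{\z\to0}\sum_\eta(\gamma_tZ\mathcal A)(\eta\z)$. By Stirling's formula and Cauchy's formula on a small torus, this value is $P_{10}(\log t)+O(T^{-1+\epsilon})$, where
\begin{equation}\label{P10}
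P_{10}(x)=\lim_{\z\to0}\sum_{\eta\in\{\pm1\}^4}Z(\eta\z)\mathcal A(\eta\z)\prod_{i=1}^4\left(\frac{e^x}{\pi^{3/2}}\right)^{\eta_iz_i}\frac{\Gamma(1/4+\eta_iz_i/2)}{\Gamma(1/4)}.
\end{equation}
Together with \eqref{split}, Lemma \ref{lem:Sigma4} and \eqref{C4}, this proves \eqref{4mom}.

The expression \eqref{P10} is the polynomial given by the recipe of \cite{CFKRS}. Replacing $\z$ by $\z/x$ shows that its degree is ten and that its leading coefficient is
\[
\mathcal A(0)\lim_{\z\to0}\sum_\eta\frac{e^{\eta_1z_1+\dots+\eta_4z_4}}{\prod_{i\le j}(\eta_iz_i+\eta_jz_j)}=\mathcal A(0)\,2^{10}\prod_{j=1}^4\frac{j!}{(2j)!}=\frac{\mathcal A(0)}{4725}.
\]
The limit here is the symplectic moment constant of \cite{KS,CFKRS}.

Finally, the central values are real, so their fourth powers are non-negative. We approximate the indicator function of $[1,2]$ from above and below by smooth functions $w$ and sum over dyadic intervals. In view of \eqref{A0}, this gives \eqref{4momsharp}.\qed

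\end{document}
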